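\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Tl}{\mathcal{T}_{\mathrm{lay}}}
\newcommand{\Te}{\mathcal{T}_{\mathrm{EP}}}
\newcommand{\Xb}{X^{\mathrm{bot}}}
\newcommand{\Xt}{X^{\mathrm{top}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
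\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{The volume conjecture for skein intertwiners of powers of pseudo-Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{57K31, 57K32, 57R56.}

\begin{document}

\begin{abstract}
We prove the Bonahon--Wong--Yang volume conjecture, at the hyperbolic character with trivial puncture weights, for all sufficiently divisible powers of every pseudo-Anosov map of every punctured surface. We deduce that every cusped hyperbolic $3$-manifold has a finite fibered cover which satisfies the conjecture. We also deduce that the intertwiner of every pseudo-Anosov map has an eigenvalue growing at least at the rate given by the volume.
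\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background on skein representations and their intertwiners}

Let $\Sigma$ be a connected oriented surface of finite type with at least one puncture, and let $q$ be a root of unity of odd order $N$. Over the Azumaya locus, an irreducible representation of the Kauffman bracket skein algebra of $\Sigma$ is determined by an $\mathrm{SL}_2$ character and a weight at each puncture \cite{BW, FKL, GJS}. Karuo and Korinman \cite{KK} studied the corresponding classification for reduced stated skein algebras. Their aim is a three-dimensional field theory built on these representations and refining the quantum hyperbolic invariants of Baseilhac and Benedetti \cite{BB}. On a mapping torus, such a theory computes the trace of an intertwiner. The central expectation is that this trace detects hyperbolic geometry.

Let $\varphi$ be a pseudo-Anosov map of $\Sigma$. The hyperbolic structure of the mapping torus $M_\varphi$ restricts to a $\varphi$-invariant character of $\Sigma$. This character, with all puncture invariants equal to $1$, defines an irreducible representation of the Chekhov--Fock algebra, and $\varphi$ preserves it up to isomorphism \cite{BL}. We denote the isomorphism by $\Omega^q_\varphi$ and normalize it by $|\det \Omega^q_\varphi|=1$. By \cite[Theorem 16]{BWY1}, it is also the intertwiner of the Azumaya representation of the skein algebra given by an invariant lift of the character with peripheral traces $-2$ and puncture weights $2$. For these data, the conjecture of Bonahon, Wong and Yang reads as follows.

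\begin{conjecture}[\cite{BWY1}]\label{conj}
For $q=e^{2\pi i/N}$ with $N$ odd,
$$\lim_{N\to\infty}\frac1N\log|\Tr\Omega^q_\varphi|=\frac{\Vol(M_\varphi)}{4\pi}.$$
\end{conjecture}

The same authors predict the limit $\Vol(M_\varphi)/4k\pi$ for $q=e^{2\pi i k/N}$. The conjecture is modelled on that of Kashaev \cite{Ka}. It was proved for the monodromy of the figure-eight knot in \cite{BWY2}, and a larger family on the once-punctured torus is announced in \cite{BWY1}. Further cases and variants for this surface and the four-punctured sphere appear in \cite{Pa, PW}. Garoufalidis and Yu \cite{GY1, GY2} related the trace to $1$-loop invariants and to quantum hyperbolic invariants. The asymptotics of the latter were recently found for the figure-eight knot \cite{BBA}. To our knowledge, no case of Conjecture \ref{conj} has been published for any other surface.

\subsection{Main results}

\begin{theorem}\label{main}
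Let $\varphi$ be a pseudo-Anosov map of a punctured surface and let $k\geq1$. There exists $m_0\geq 1$ such that, for every positive multiple $m$ of $m_0$,
$$\lim_{N\to\infty}\frac1N\log\big|\Tr\Omega^{q}_{\varphi^m}\big|=\frac{\Vol(M_{\varphi^m})}{4k\pi},\qquad q=e^{2\pi ik/N},$$
where $N$ runs over the integers prime to $2k$.
\end{theorem}

Cusped hyperbolic $3$-manifolds virtually fiber \cite{Ag, Wi}, so we obtain:

\begin{corollary}
Every cusped hyperbolic $3$-manifold of finite volume has a finite fibered cover whose monodromy satisfies Conjecture \ref{conj}.
\end{corollary}

The dimension of the representation is a fixed power of $N$, and $\Omega^q_{\varphi^m}=(\Omega_\varphi^q)^m$ up to a unimodular scalar. This gives a consequence for $\varphi$ itself.

\begin{corollary}
For every pseudo-Anosov map $\varphi$ and $q=e^{2\pi i/N}$, the spectral radius of $\Omega^q_\varphi$ is at least $\exp\big(N\Vol(M_\varphi)/4\pi-o(N)\big)$. In particular, $\Omega^q_\varphi$ has infinite projective order for all large odd $N$.
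\end{corollary}

We do not prove Conjecture \ref{conj} for $m=1$, and $m_0$ is not effective. We also do not treat the other invariant characters and weights allowed in \cite{BWY1}.

The trace is a state sum on a layered triangulation, and two things obstruct a saddle point analysis of it. The triangulation need not be geometric, so the hyperbolic structure might fail to contribute. Moreover, the gluing equations can have approximate solutions at infinity, to which volume rigidity does not apply. We avoid saddle points altogether.

State integrals define an analytic cocycle which relates the state sums at different roots of unity. A parabolic element turns it into a recursion in $N$, whose limiting eigenvalues are governed by the volumes of the approximate solutions. On a subdivision of the Epstein--Penner decomposition the cocycle contracts one vector at the rate of the volume, and this forces growth. On the layered triangulation of a high power, we allow errors in the gluing equations only in two distant zones. Hartogs' theorem then shows that an approximate solution of large volume contributes only if it is exact across both zones. In that case it is the hyperbolic structure.

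Several tools come from earlier work. The state integrals are those of Andersen--Kashaev \cite{AK}, in the symplectic form due to Dimofte \cite{Di}. Their factorization at rational points was proved in dimension one by Garoufalidis and Kashaev \cite{GK}, whose residue lemma we iterate. The cocycle is the one discovered by Garoufalidis and Zagier \cite{GZ}; see also \cite{Wh}. The passage from flips to tetrahedra goes back to \cite{FK, TY}. The rigidity argument adapts that of Gromov and Thurston, in the form given in \cite{BBI}.

\subsection{Plan of the paper}
Section \ref{sec_sums} expresses the trace as a state sum, and Section \ref{sec_int} studies state integrals. We construct the cocycle in Section \ref{sec_coc} and prove the lower bound in Section \ref{sec_low}. Sections \ref{sec_lay} and \ref{sec_rig} analyze the layered triangulation. Theorem \ref{main} is proved in Section \ref{sec_proof}. Appendix \ref{app} lists the notation.

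\section{State sums}\label{sec_sums}

\subsection{Gluing data}

\begin{convention}
After passing to a power, we assume that $\varphi$ fixes each puncture. We fix a sequence of flips from an ideal triangulation of $\Sigma$ to its image under $\varphi$, and call it a \textbf{period}. Stacking $m$ periods, with $m$ large, gives the layered triangulation $\Tl$ of $M=M_{\varphi^m}$. We set $V=\Vol(M)$ and $\e(t)=e^{2\pi it}$. \emph{Generic} means outside a countable union of proper analytic subsets.
\end{convention}

Let $\Te$ be a subdivision of the Epstein--Penner decomposition of $M$ into positive and flat ideal tetrahedra \cite{PP}. Both triangulations are essential, and each admits a $2$--$3$ move which keeps it essential. In $\Te$, use a face between a positive tetrahedron and a different tetrahedron. In $\Tl$, no tetrahedron is glued to itself, and if no face could be used then the universal cover would have only four cusps. By the main theorem of \cite{KSS}, two such triangulations are joined by $2$--$3$ and $3$--$2$ moves through essential triangulations. Let $\mathcal T$ be a triangulation on this path, with $n$ tetrahedra.

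\begin{definition}[Gluing data]
\begin{enumerate}
\item The \textbf{corners} $\sa_j,\sa_j',\sbb_j$ of the $j$-th tetrahedron are its pairs of opposite edges, in cyclic order. Let $\widehat P$ be the abelian group generated by the corners and a symbol $\mathbf 1$, with relations $\sa_j+\sa_j'+\sbb_j=\mathbf 1$. Then $\widehat P=P\oplus\Z\mathbf 1$, where $P$ has basis $\sa_j,\sbb_j$ and symplectic form $\omega(\sbb_j,\sa_j)=1$.
\item The \textbf{edge vector} of an edge is the sum of its corners minus $2\cdot\mathbf 1$. The \textbf{peripheral vector} of a cusp is the signed sum of corners along the boundary of the fiber. The images of these vectors in $P$ span a Lagrangian subspace \cite{NZ}. Let $\Lambda$ be its group of integer points. The vectors themselves are of the form $w-\nu(w)\mathbf 1$, for a linear form $\nu$ on $\Lambda$.
\item Let $Y=(\C\setminus\{0,1\})^n$. For $z\in Y$, define monomials $z^w$, $w\in P$, by $z^{\sa_j}=z_j$ and $z^{\sbb_j}=z''_j=1-1/z_j$. The \textbf{gluing map} $g:Y\to\operatorname{Hom}(\Lambda,\C^*)$ is given by $g(z)^w=(-1)^{\nu(w)}z^w$. We write $\Jac=\det(\partial\log g/\partial\log z)$ and $\D(z)=\sum_jD(z_j)$, where $D$ is the Bloch--Wigner function.
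\end{enumerate}
\end{definition}

Let $z_0$ be the shapes of the hyperbolic structure. Let $z_*$ be the one of $z_0,\bar z_0$ with $\D(z_*)=-V$.

\begin{lemma}\label{lem_geo}
The form $\nu$ is integral, $g(z_0)=1$, and $g$ is \'etale at $z_0$.
\end{lemma}

\begin{proof}
A $2$--$3$ move identifies $(P,\Lambda,\nu)$ with the symplectic reduction of the new data by the new edge. So each of the first two claims can be checked on one triangulation. On $\Tl$, the form $\nu$ is the restriction of the taut angle structure, divided by $\pi$. On $\Te$, the logarithms of the shapes restrict to $\pm i\pi\nu$ on $\Lambda$.

A vector in $\ker dg$ is an infinitesimal deformation of the holonomy and of its peripheral fixed points, which keeps one eigenvalue constant on each cusp. To first order, the ratio of the two peripheral logarithms is the cusp shape, so both are constant. The holonomy does not move, by infinitesimal rigidity \cite{Ga}. Neither does the fixed point of a nontrivial parabolic with constant eigenvalue.
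\end{proof}

Consider an arc in $Y$, or a divisor at infinity, along which $g$ has a limit in the torus. Its \textbf{valuation vector} $S$ is defined by $\omega(S,w)=\operatorname{ord}z^w$. It lies in $\Lambda$, and it is a combination of corners whose shapes tend to $1$. Hence
\begin{equation}\label{tame}
g^S\longrightarrow\pm1 .
\end{equation}

\subsection{Cyclic state sums}
For $x\in\C$ put $q=e^{i\pi x}$. The quantum torus $\mathbb T_x$ has basis $e^w$, $w\in P$, with $e^we^{w'}=q^{\omega(w,w')}e^{w+w'}$. We set $e^{\mathbf 1}=-q$. Let $\mathcal M_x$ be the module generated by a vector $\psi$ subject to
\begin{equation}\label{tet}
(e^{\sbb_j}+e^{-\sa_j}-1)\psi=0\qquad(1\le j\le n).
\end{equation}
These relations are invariant under cyclic relabelling of the corners.

Let $x=a/c$ be in lowest terms, with $c>0$. We call $x$ \textbf{even} if $ac$ is even. For $z\in Y$, let $\mathscr H_z$ be the irreducible representation of $\mathbb T_x$ in which $e^{c\sa_j}=z_j$ and $e^{c\sbb_j}=z_j''$. We give it the inner product for which each $e^w$ is a scalar multiple of a unitary. It contains a unique line of solutions of \eqref{tet}, spanned by a tensor product $\psi_z$. We normalize each factor so that its $c$ coordinates in an orthonormal eigenbasis of $e^{\sa_j}$ have a product of modulus $1$.

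The form $Q(\sum k_j\sa_j+l_j\sbb_j)=\sum k_jl_j$ is linear modulo $2$ on $\Lambda$. Choose $\epsilon\in\Lambda^*$ with $\epsilon\equiv\nu+Q$ modulo $2$. For $\xi\in\Lambda^*_\C$ put
$$\mu=i\pi(1+x)\nu+2\pi i\xi .$$
The operators $e^w$, $w\in\Lambda$, have a joint eigenline in $\mathscr H_z$ with eigenvalues $e^{\mu(w)}$ exactly when
\begin{equation}\label{branch}
g(z)=\e(c\xi+ac\,\epsilon/2).
\end{equation}

\begin{definition}[State sums]
Suppose that \eqref{branch} holds. Let $B_z(x,\xi)(w)$ be the coordinate of $e^w\psi_z$ along a unit vector of this eigenline. For even $x$, put $J_x(\mathcal T)=|B_{z_0}(x,0)(0)|$.
\end{definition}

Up to a unimodular factor, $B_z(x,\xi)$ depends only on $\xi$ modulo $\Lambda^*$. The isomorphism $e^w\mapsto(-1)^{Q(w)}e^w$ and complex conjugation give
\begin{equation}\label{sym}
B_z(x\pm1,\xi\pm\epsilon/2)(w)=(-1)^{Q(w)}B_z(x,\xi)(w),\qquad B_{\bar z}(-x,-\bar\xi)=\overline{B_z(x,\xi)}.
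\end{equation}

\subsection{Flips}\label{sec_flips}
Consider a sequence of $n$ flips, and let $\sa_i$ be the corner formed by the two diagonals of the $i$-th flip. The lattice spanned by the edges of a triangulation carries the usual skew form. When an edge $e$ is replaced by $e'$, we identify the new lattice with the old one by $e'\mapsto-e$ and $f\mapsto f+n'e$. Here $n'$ and $n''$ count the corners $\sa_i'$ and $\sbb_i$ along $f$, and $\langle e,f\rangle=n''-n'$. All the lattices become one lattice $\Gamma$, and the flipped edges become vectors $e_1,\dots,e_n$ in it.

The Chekhov--Fock algebra has basis $X^u$, $u\in\Gamma$, with $X^uX^{u'}=q^{\langle u,u'\rangle}X^{u+u'}$. Regard a state $f_i$ of the $i$-th tetrahedron as a function of $X^{e_i}=e^{\mathbf 1-\sa_i}$. Then \eqref{tet} becomes $\psi(q^{-2}X)=(1+q^{-1}X)\psi(X)$. So the quantum change of coordinates is conjugation by $\psi(X^{e_i})$ \cite{FG}. Put
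$$\op(f_1\otimes\dots\otimes f_n)=f_n(X^{e_n})\cdots f_1(X^{e_1}).$$

A \textbf{path} is a sequence $u_0,\dots,u_n$ with $u_i=u_{i-1}+k_ie_i$. Its vector is
$$w(u)=\sum_i\big(k_i(\mathbf 1-\sa_i)+\langle e_i,u_i\rangle\sbb_i\big).$$
Commuting through one factor at a time gives
\begin{equation}\label{path}
X^{u_n}\op(f)X^{-u_0}=\op(e^{w(u)}f).
\end{equation}
Consider the path which equals an edge while that edge exists, and which is $0$ otherwise. Its vector is the edge vector. Cut this path at a layer. The two halves give the shear coordinate of the edge computed from below, and the inverse of the one computed from above. The sum of the lower halves around a puncture is a peripheral vector.

We use \eqref{path} in two ways. First let $x$ be generic. By \eqref{path}, the quotient of $\mathcal M_x$ by the equations $e^{w(u)}=1$, for all paths with $u_0=u_n=0$, embeds in the tensor product of the bimodules generated by the $\psi(X^{e_i})$. Suppose that an element $b$ is a Laurent polynomial in every layer. It can then be moved through each factor, so in this quotient
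\begin{equation}\label{skein}
\big(b(\Xt)-b(\Xb)\big)\psi=0 .
\end{equation}
Here $\Xt$ and $\Xb$ are the monomials given by the half edges. The paths concerned are the combinations of the \textbf{inner edges}, which are those both created and flipped within the sequence.

Relation \eqref{skein} applies to the quantum trace $b$ of the Chebyshev polynomial $T_{2l}(\alpha)$ of a simple closed curve $\alpha$ \cite[Theorem 1.2]{AlK}. At an even $x=a/c$, the element for $l=c$ specializes to the classical function $\operatorname{tr}(\alpha^2)$ of the variables $X^c$ \cite[Theorem 21]{BW}.

Next let $x$ be even. Choose a logarithm $Z\in P^*_\C$ of $z$ with $e^{Z/c}=e^\mu$ on $\Lambda$. Choose a unitary representation $U^u$ of the Chekhov--Fock algebra with $U^{cu}=1$. Then \eqref{path} holds with $U^u$ in place of $X^u$, and with the unitaries $e^{-Z(w)/c}e^w$, $w\in P$, in place of the $e^w$. The operator $\op(\psi_z)$ is invertible. When $Z$ satisfies the logarithmic edge equations, $\op(\psi_z)$ intertwines the representations whose central characters are the shear coordinates of the first and last layers.

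\subsection{Invariance and traces}

\begin{lemma}\label{lem_inv}
For even $x=a/c$, the numbers $J_x(\Tl)$ and $J_x(\Te)$ agree up to a factor between $(2c)^{-C}$ and $(2c)^C$, with $C$ independent of $x$.
\end{lemma}

\begin{proof}
We first relabel the corners of one tetrahedron. Take the geometric means of the moduli of the coordinates of $\psi_z$ in the eigenbases of $e^{\sa}$ and of $e^{\sbb}$. The logarithm of their ratio is harmonic in $z$. In the first basis, consecutive coordinates have ratios of modulus $|1-\zeta z^{-1/c}|\,|z''|^{-1/c}$, with $\zeta^c=1$. This and cyclic symmetry give the behaviour at $0$, $1$ and $\infty$. It follows that the ratio is $|1-z|^{(c-1)/2c}$, which is bounded above and below as $c$ varies.

After relabelling, the two sides of a $2$--$3$ move are the two sequences of flips joining two triangulations of a pentagon. Here $\Gamma=\Z^2$. By \eqref{path} and Schur's lemma, $\op$ is an isometry on the first side, and the projection to the eigenspace of the new edge on the second, in both cases up to a fixed power of $c$. The resulting identification is the symplectic reduction of Lemma \ref{lem_geo}. The two operators $\op(\psi_z)$ implement the same change of coordinates and have unimodular determinants. Hence they agree up to a unimodular scalar.
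\end{proof}

\begin{proposition}\label{prop_trace}
\begin{enumerate}
\item For $x=2k/N$, the numbers $|\Tr\Omega^q_{\varphi^m}|$ and $J_x(\Tl)$ agree up to a factor $N^{O(1)}$.
\item Given $k$, there exists $m_1$ such that $J_{-N/2k}(\Tl)\neq0$ whenever $m_1$ divides $m$ and $N$ is prime to $2k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bar\Gamma$ be the quotient of $\Gamma$ by its radical. The sums of edges around the punctures span the radical rationally, and the dual lattice satisfies $2\bar\Gamma^\vee\subset\bar\Gamma\subset\bar\Gamma^\vee$ \cite{BL}. Since $\varphi$ is pseudo-Anosov, every edge is eventually flipped, so the $e_i$ generate $\Gamma$.

Call a path in $\bar\Gamma_\R$ closed if the monodromy sends $u_n$ to $u_0$. Closed paths form a space of dimension $n$, and their vectors include the edge and peripheral vectors. So their vectors fill $\Lambda_\R$. If such a vector is integral, then all $\langle e_i,u_0\rangle$ are integers and the path lies in $\bar\Gamma^\vee$.

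Let $U$ be the irreducible representation with trivial central character of the quantum torus of $\bar\Gamma$ if $c$ is odd, and of $\bar\Gamma^\vee$ if $c$ is even. In both cases the center corresponds to $c\bar\Gamma$. Let $R$ be a unitary implementing the monodromy. Take $Z$ periodic, with $Z|_\Lambda=i\pi(a+c)\nu$. By \eqref{path}, the functional $f\mapsto\Tr(R\op(f))$ is invariant under the unitaries of $\Lambda$. (For odd $c$, invariance under $2\Lambda$ suffices.) It is therefore a multiple of the coordinate which defines $J_x$.

(1) For odd $c$, each $U^{e_i}$ has all $c$-th roots of unity as eigenvalues with equal multiplicities. So $R\op(\psi_{z_0})$ has unimodular determinant, and it is $\Omega^q_{\varphi^m}$. On monomials the functional takes the values $\Tr(RU^u)$, up to phases. These are bounded by the dimension, and one of them has modulus at least $1$. So the multiple is $N^{O(1)}$.

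(2) Here $R\op(\psi_{z_0})$ is the $m$-th power of an invertible matrix, and finitely many such matrices occur as $x$ varies modulo $2$. Reduce them modulo a maximal ideal of large residue characteristic in a finitely generated ring of definition. Some power $m_1$ of each becomes the identity. The traces of the powers divisible by $m_1$ are then nonzero, and so is $J_x$.
\end{proof}

\section{State integrals}\label{sec_int}

\subsection{Definition and continuation}
For $x=b^2>0$, let $\psi(\mu)=\Phi_b\big((i\pi(1+x)-\mu)/2\pi b\big)$, where $\Phi_b$ is Faddeev's quantum dilogarithm \cite[Appendix A]{AK}. It satisfies
$$\psi(\mu+2\pi ix)=(1-e^{-\mu})\psi(\mu),\qquad\psi(\mu+2\pi i)=(1-e^{-\mu/x})\psi(\mu),$$
and $|\psi(\mu)\psi(\bar\mu+2\pi i(1+x))|=1$. For positive \textbf{angles} $\theta,\theta',\theta''$ with sum $\pi(1+x)$, the function
$$\psi_\theta(t)=e^{-\theta''t/2\pi x}\psi(t+i\theta)$$
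is a Schwartz function on $\R$.

Complete a basis of $\Lambda$ to a symplectic basis, so that $P=\Lambda\oplus\Lambda^*$. Apply the unitary metaplectic operator of this change of basis to $\bigotimes_j\psi_{\theta_j}$. The angles define a linear form on $P$, with values $\theta_j$ on $\sa_j$ and $\theta_j''$ on $\sbb_j$. Denote its components by $\theta_\Lambda$ and $\theta_{\Lambda^*}$. Up to a phase, the result is
$$e^{-\theta_{\Lambda^*}(t)/2\pi x}\,\Psi(t+i\theta_\Lambda),$$
for a single holomorphic function $\Psi(\mu)$ on a tube. It is also holomorphic in $x$ near the positive axis. We write $\Psi(x,\xi)$ when we use the variable $\xi$.

The torus $\mathbb T_x$ acts on functions of $\mu$. An element $w\in\Lambda$ acts by the factor $e^{\mu(w)}$, and $w\in\Lambda^*$ acts by the translation $2\pi ixw$. The torus $\mathbb T_{1/x}$ acts in the same way on the variable $\mu/x$. The two actions commute.

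\begin{lemma}
The function $\Psi$ extends meromorphically to all $\xi$, for $x$ in a neighborhood of $\R_{>0}$. It satisfies \eqref{tet} for both tori.
\end{lemma}

\begin{proof}
The module $\mathcal M$ over $\C(q)$ has polynomial growth of degree $n$. So it has finite rank over the commutative algebra spanned by $e^\Lambda$. In each coordinate direction, $\psi$ therefore satisfies a nonzero difference equation of step $2\pi ix$, with coefficients polynomial in $q$ and $e^\mu$. For $x$ in a small open set near $0$, these equations fit inside the tube and extend $\Psi$ to all $\mu$. The Hartogs--Levi extension theorem \cite{Siu} gives the extension for the other values of $x$. The relations hold for small, respectively large, $x$, and hence for all $x$.
\end{proof}

\subsection{Factorization at rational points}

\begin{theorem}\label{thm_fact}
Let $x=a/c>0$ and let $\xi$ be generic. Then \eqref{branch} has finitely many solutions $z$, and $\Psi=\sum_z\Psi_z$ where, for $w,w'\in\Lambda^*$,
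\begin{equation}\label{fact}
\Psi_z(x,\xi+xw+w')=\kappa_z\,B_z(x,\xi)(w)\,B_z(1/x,\xi/x)(w').
\end{equation}
The scalar satisfies
\begin{equation}\label{kappa}
|\kappa_z|=\frac{e^{\D(z)/2\pi ac}\,|z^{\re\xi}|^{1/a}\,G(z)^{1/a+1/c}}{|\Jac(z)|},\qquad G(z)=\Big(|z^\nu|\Big/\prod_j|z''_j|\Big)^{1/2}.
\end{equation}
\end{theorem}

\begin{proof}
The translations of $\xi$ by $a\Lambda^*$ are central in both tori, and \eqref{tet} implies $(e^{c\sbb_j}+e^{-c\sa_j}-1)\Psi=0$. So the central translates of $\Psi$ at $\xi$ define a functional on the coordinate ring of the fiber \eqref{branch}. Since $\Psi\neq0$, the map $g$ is dominant, and its generic fiber is finite and reduced. Thus $\Psi$ is a sum of eigenfunctions $\Psi_z$ of the central translations.

On a coset of $c^{-1}\Lambda^*$, the eigenfunctions of type $z$ form the tensor product of the representations $\mathscr H_z$ of the two tori. This gives \eqref{fact}. The squared norm on that space is the mean of $|f(\mu)|^2|z^{\im\mu}|^{-1/\pi a}$.

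\emph{Claim: $\|\Psi_z\|\,|\Jac(z)|$ does not depend on the symplectic basis of $P$.} The construction above applies to any such basis, so we check the claim on generators of $\mathrm{Sp}_{2n}(\Z)$. It is clear for linear changes of variables and for multiplication by Gaussians. There remains the Fourier transform in one variable $\mu$, with kernel $K=e^{i\mu\mu'/2\pi x}/2\pi\sqrt x$.

Fix the other variables generically. Let $h_z$ be the multiplier of $\Psi_zK$ under $\mu\mapsto\mu+2\pi ia$. The function $F=\sum_z\Psi_zK/(1-h_z)$ is meromorphic, and $F(\mu)-F(\mu+2\pi ia)=\Psi K$. Integrate $F$ around a long rectangle of height $2\pi a$. The integral along the right side has a limit, which is meromorphic in $\mu'$ on a vertical half strip. By induction, the $\Psi_z$ grow at most exponentially in the rectangle. So this limit vanishes for large $\im\mu'$, and therefore identically. The left side is treated in the same way.

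The poles of $F$ whose position does not depend on $\mu'$ contribute generalized eigenfunctions of the central translation in $\mu'$, with constant eigenvalues. For the solutions $z$ in the new basis, this eigenvalue varies with $\mu'$. By the decomposition already proved, the contributions of these poles cancel. For each new solution $z$, the equation $h_z=1$ gives $ac$ simple poles, spaced by $2\pi i/c$. Their contribution is the unitary finite Fourier transform of $\Psi_z$, multiplied by the ratio of the two Jacobians. This proves the claim on an open set, and hence in general.

It remains to compute in the basis $\sa_j,\sbb_j$, for one tetrahedron. The mean of $\log|\psi(\mu)|-\frac{\im\mu}{2\pi a}\log|z''|$ over the coset equals
$$\frac{D(z)}{2\pi ac}-\frac12\Big(\frac1a+\frac1c\Big)\log|z''|.$$
Indeed, the difference is harmonic on $\C\setminus\{0,1\}$ with at most logarithmic growth, so it is a combination of $1$, $\log|z|$ and $\log|z''|$. It vanishes for $z>0$, by the reflection property of $\psi$. Formula \eqref{kappa} follows.
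\end{proof}

For $x<0$ we put $\Psi(x,\xi)=\overline{\Psi(-\bar x,-\bar\xi)}$. By \eqref{sym}, Theorem \ref{thm_fact} still holds with three changes: $w'$ becomes $-w'$ on the left of \eqref{fact}, $\xi/x$ becomes $\xi/|x|$, and $G^{1/a}$ becomes $G^{1/|a|}$.

\begin{lemma}\label{lem_poles}
Over the positive axis, the poles of $\Psi$ form a locally finite union of hyperplanes $\langle S,\xi\rangle=\alpha+\beta x$, with $S\in\Lambda$ and $2\alpha,2\beta\in\Z$.
\end{lemma}

\begin{proof}
Let $x$ be rational. Where $g$ is proper, \eqref{kappa} shows that $\Psi(x,\cdot)$ is locally square integrable, hence holomorphic. By \eqref{tame}, its poles lie on hyperplanes $2c\langle S,\xi\rangle\in\Z$, for a fixed finite set of vectors $S$. A polar component is therefore locally of the form $\langle S,\xi\rangle=f(x)$, with $2cf(a/c)\in\Z$. The second differences of $2cf(a/c)$ in $(a,c)$ are $O(1/c)$, so they vanish for large $c$. Hence $f$ is affine, with half-integral coefficients.
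\end{proof}

\section{The modular cocycle}\label{sec_coc}

\subsection{Families}
We shall need to restrict $\xi$ to a subspace.

\begin{definition}[Families]\label{def_fam}
Let $\ft\subset\Lambda^*_\C$ be a rational subspace with lattice $\ft_\Z$. Let $\mathcal U\subset\e(\ft)$ be a dense Zariski open set such that each of its points has $d$ preimages under $g$, all \'etale. A \textbf{good point} is a pair $(x,\xi)$ with $x$ rational, $\xi\in\ft+\C\epsilon$, and the right side of \eqref{branch} in $\mathcal U$. We call $\ft$ a \textbf{family} if, for some choice of $\epsilon$ and $\mathcal U$, the following hold at every good point.
\begin{enumerate}
\item If $x\neq0$, the restriction of $\Psi$ to $\ft+\C\epsilon$ is holomorphic at $(x,\xi)$ and equals $\sum_z\Psi_z$ there.
\item The $d$ functions $B_z(x,\xi)$ on $\ft_\Z$ are linearly independent.
\end{enumerate}
\end{definition}

By Theorem \ref{thm_fact} and Lemma \ref{lem_poles}, the whole space $\Lambda_\C^*$ is a family.

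Fix a family. We work on the translates of $\ft$ by the lines $\xi=0$, $\xi=\pm\epsilon/2$ and $\xi=\epsilon x/2$. Introduce symbols $e_w$, $w\in\ft_\Z$. Pair those at $(x,\xi)$ with those at $\iota(x,\xi)=(1/x,\xi/|x|)$ by
$$\Pi(e_w,e_{w'})=\Psi(x,\xi+xw+\operatorname{sgn}(x)w').$$
At good points $\Pi$ has rank $d$, so it has rank $d$ over the meromorphic functions. Let $\mathcal V$ be the span of the symbols modulo the kernel of $\Pi$. Near a good point the symbols generate a free sheaf of rank $d$, and the $B_z$ form a basis of its dual fiber. In this basis $\Pi$ is diagonal, with entries $\kappa_z$.

By \eqref{sym}, $\mathcal V$ is invariant under integral translations of $\xi$ and under $T(x,\xi)=(x+1,\xi+\epsilon/2)$. This defines $\mathcal V$ across $x=0$. For $u\in\ft_\Z$, the \textbf{shift} $\sigma_u:e_w\mapsto e_{w+u}$ identifies $\mathcal V$ at $(x,\xi+xu)$ with $\mathcal V$ at $(x,\xi)$.

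The following four maps preserve the line $\xi=0$ and the even rationals:
\begin{gather*}
(x,\xi)\mapsto(x+2,\xi),\qquad\iota,\\
\mathsf p=T\iota T^{-2}\iota T:(x,\xi)\mapsto\frac{(x,\xi)}{1+2x}\quad(x>-\tfrac12),\qquad
\mathsf r=T\iota T^{-1}\iota T:(x,\xi)\mapsto\frac{(-1,\xi)}{x}\quad(x>0).
\end{gather*}

\begin{definition}[Words]
A \textbf{word} is a composite of these four maps and their inverses, with an even total number of inversions $\iota$. It is defined at $x$ if the stated inequalities hold and $\iota$ is never applied at $0$.
\end{definition}

The word $\mathsf p$ is defined at $0$. Continued fractions with even partial quotients show that the points $\delta(0)$, for words $\delta$ defined at $0$, are dense in $\R$.

Two consecutive pairings define an isomorphism, by $\Pi_1(Wf,\cdot)=\Pi_2(\cdot,f)$. So a word $\gamma$ gives a meromorphic isomorphism $W_\gamma$ from $\mathcal V$ at $\gamma(x,\xi)$ to $\mathcal V$ at $(x,\xi)$. It is holomorphic at good points, and it commutes, up to constant signs, with the translations of $\xi$ by $\ft_\Z+x\ft_\Z$. At a good point,
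\begin{equation}\label{lambda}
B_z(x,\xi)\circ W_\gamma=\lambda_z\,B_z(\gamma(x,\xi)),\qquad
|\lambda_z|=\big(e^{\D(z)/2\pi}|z^{c\re\xi}|\big)^{\ell}\,G(z)^{1/c'-1/c}.
\end{equation}
Here $c'$ is the denominator of $\gamma x$, and $\ell=\sum_j(-1)^j/a_jc_j$, where $a_j/c_j$ is the point at which the $j$-th inversion is applied.

To check this, write the current line as $\xi=s_1+s_2x$. Its contribution to \eqref{kappa} is $|z^{s_1}|^{1/a}|z^{s_2}|^{1/c}$. These factors cancel between consecutive inversions, as do the Jacobians and the intermediate powers of $G$. For the word $\mathsf p$ we have $\ell=-2$ at $x=0$, and $\ell=O(c^{-2})$ for $x>0$.

\subsection{A stable vector bundle}
The points $(x,0)$ are usually not good. We construct a bundle on which the cocycle is nevertheless regular there.

Fix $v\in\ft_\Z$ such that $\e(\C v)$ meets $\mathcal U$. Each of our lines spans a \textbf{plane} with the direction $v$. Fix also a finite set of shifts containing $\sigma_v$. Choose generic constant linear combinations $\mathbf b_1,\dots,\mathbf b_d$ of sufficiently many symbols. In this basis, $\Pi$ and the chosen shifts are holomorphic and invertible at some point of each plane. Let $\E^\pm$ be the free sheaf with basis $\sigma_v^{\pm k}\mathbf b_j$, and put $\E=\E^-$.

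\begin{lemma}\label{lem_bundle}
For large $k$, the following hold along each line, outside a discrete set of values of $x$ in the domain of definition.
\begin{enumerate}
\item The sheaves $\E^\pm$ do not depend on $k$, and the chosen shifts act invertibly on them.
\item The pairing $\Pi$ between $\E^+$ and $\E^-$ is perfect.
\item Each $W_\gamma$ is a holomorphic isomorphism of $\E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The singular set of a shift meets the plane in a curve which is periodic under $v$. Only finitely many of its components meet a compact fundamental domain over a given real $x$. So it contains only finitely many of the translates of the line by $jxv$, $j\in\Z$. This proves (1).

If (2) failed, then by (1) it would fail for the bases $\sigma_v^k\mathbf b$ and $\sigma_v^{-k'}\mathbf b$, for all large $k$ and $k'$. The singular set of $\Pi$ in the basis $\mathbf b$ would then contain all the translates of the line by $(kx-\operatorname{sgn}(x)k')v$. Infinitely many of them meet a fixed compact set. So the singular set would contain the plane, which is excluded. Statement (3) follows from (2).
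\end{proof}

\subsection{Parabolic elements}
Let $x_0=a_0/c_0=\delta(0)$, and put $A=W_{\delta\mathsf p\delta^{-1}}$. The word $\delta\mathsf p\delta^{-1}$ fixes every point $(x_0,\xi)$, and it is tangent to the identity at $(x_0,0)$. It commutes with the translations
$$\mathsf s_u:\xi\mapsto\xi+(c_0x-a_0)u,\qquad u\in\ft_\Z .$$
These act on $\mathcal V$ by $\sigma_u^{c_0}$. At $x=x_0$, this is multiplication by $z^u$ in the coordinates $B_z$.

\begin{proposition}\label{prop_cusp}
Every interval contains a subinterval $I$ with the following property. For $k$ large enough and for all but finitely many $x_0=\delta(0)$ in $I$, the map $A$ is a holomorphic automorphism of $\E$ at $(x_0,0)$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the singular set of $\sigma_v$ in the basis $\mathbf b$. Choose a compact interval $I$ over which $\mathcal S$ meets the plane, near its real points, in finitely many graphs modulo $v$. Let $L$ bound their slopes. Take $k$ so large that none of the lines $\xi=jxv$ with $|j+k|\le2L+1$ lies in $\mathcal S$. Discard the finitely many $x_0$ at which one of these lines meets $\mathcal S$. Discard also those at which our basis fails to be a basis at the generic point of the vertical line $\{x_0\}\times\C v$. The generic point of this line is good, so $A$ is holomorphic there.

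Suppose that $A$ has a polar component $H$ through $(x_0,0)$, and let $H'$ be its image under the word. Then $H$ meets the plane in a curve which is not vertical. Call an integer $j$ bad if $H+jxv$ or $H'+jxv$ lies in $\mathcal S$. A branch of this curve and its image have the same slope, and translation by $jxv$ adds $j$ to the slope. So the bad integers lie in an interval of length $2L$. None of them satisfies $|j+k|\le2L+1$, so they all lie on one side of $-k$.

We may therefore shift the basis arbitrarily far in the other direction without changing the sheaf along $H$ or $H'$. Since $A$ commutes with $\mathsf s_v$, infinitely many translates $\mathsf s_v^jH$ are polar. They are distinct, and they all pass through $(x_0,0)$. This contradicts meromorphy. The same argument applies to $A^{-1}$.
\end{proof}

By \eqref{lambda}, for generic $\xi$ the matrix $A(x_0,\xi)$ is diagonal in the coordinates $B_z$, with
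\begin{equation}\label{eigen}
|\lambda_z|=e^{-\D(z)/\pi}\,|z^{c_0\re\xi}|^{-2}.
\end{equation}

\section{A lower bound from the Epstein--Penner decomposition}\label{sec_low}

\begin{theorem}\label{thm_low}
There are words $\gamma_1,\dots,\gamma_r$ defined at $0$ such that, as an even $x$ tends to $0^+$ with bounded numerator,
$$J_{-1/x}(\Tl)\le e^{-(V-o(1))/2\pi x}\sum_iJ_{\gamma_ix}(\Tl).$$
\end{theorem}

By Lemma \ref{lem_inv}, it suffices to prove this for $\Te$. We use the family $\Lambda_\C^*$. We label each flat tetrahedron so that its angle $\pi$ is at $\sa_j$. We choose $v$ with an extension to $P_\R$ which increases both zero angles of every flat tetrahedron.

\begin{lemma}\label{lem_decay}
Let $w=w_0+kv$, with $w_0$ real and $k$ large. For small $x>0$, the function $\Psi$ is holomorphic at $(x,xw)$, and
$$|\Psi(x,xw)|\le e^{-(V-o(1))/2\pi x}.$$
\end{lemma}

\begin{proof}
Multiply the hyperbolic angles by $1+x$, and add $2\pi x$ times an extension of $w$. The new angles are at least a constant times $x$, and they converge to the hyperbolic ones. So the point lies in the tube.

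Uniformly for $\im\mu$ in a compact subset of $(0,2\pi)$, one has \cite[Section 7]{BGP}
$$\log|\psi(\mu+i\pi x)|=\frac{\im\Li_2(e^{-\mu})}{2\pi x}+O(x).$$
Consider the function $\im\Li_2(e^{-t-i\theta})-\theta''t$, for angles with sum $\pi$. It is concave in $t$, and its maximum is minus the volume of the ideal tetrahedron with these angles. It is also at most $C-\min(\theta',\theta'')|t|$. Hence $\prod_j\|\psi_{\theta_j}\|_2\le e^{-(V-o(1))/2\pi x}$. We conclude by unitarity and the mean value inequality, on a ball whose radius is a small multiple of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_low}]
By Lemma \ref{lem_decay}, $e_0$ pairs holomorphically with $\E^+$ along the line $\xi=0$. So $e_0$ is a section of $\E$ outside a discrete set of $x$. We restrict all sections to this line.

Choose an interval, and words $\gamma_i$ defined on it, such that the sections $W_{\gamma_i}e_0$ are linearly independent and their number is maximal. After composing with a word which sends $0$ into the interval, we may assume that the $\gamma_i$ are defined at $0$. By maximality, for small $x>0$,
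$$W_{\mathsf r}e_0=\sum_ic_i(x)\,W_{\gamma_i}e_0 .$$

The word $\mathsf r$ involves two pairings. The first is taken at $1+x$, so it is meromorphic at $x=0$. The second is taken at $x'=-x/(1+x)$. It pairs $e_0$ with the basis of $\E^+$, and its values are combinations of the conjugates of $\Psi(|x'|,|x'|(\epsilon/2+w+kv))$, for finitely many $w$. Lemma \ref{lem_decay} and Cramer's rule give $|c_i(x)|\le e^{-(V-o(1))/2\pi x}$.

Now apply $B_{z_0}(x,0)$. Since $g$ is \'etale at $z_0$, formula \eqref{lambda} holds at $\xi=0$ by continuity. Its scalars are bounded above and below.
\end{proof}

\section{Families on the layered triangulation}\label{sec_lay}

From now on $\mathcal T=\Tl$, labelled as in Section \ref{sec_flips}.

\subsection{Zones and slabs}
Every edge survives for a bounded number of periods. A \textbf{zone} is a block of consecutive periods, of a fixed length exceeding this bound. We choose two zones $F_1$ and $F_2$ at opposite places in the cycle of $m$ periods.

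\begin{definition}[Slabs]
Let $\mathcal I\subset\{1,2\}$ be nonempty.
\begin{enumerate}
\item The \textbf{slabs} of $\mathcal I$ are the components of the complement of the zones $F_i$, $i\in \mathcal I$.
\item The space $\fs_{\mathcal I}\subset\Lambda^*_\C$ is the annihilator of the inner edges of the slabs. The space $\ft_{\mathcal I}\subset\fs_{\mathcal I}$ is the subspace which also annihilates the peripheral vectors of the slabs. We put $Y_{\mathcal I}=g^{-1}(\e(\ft_{\mathcal I}))$.
\item The \textbf{boundary monomials} are the $z_j,z_j''$ of the tetrahedra in these zones, and the coordinates $\Xb,\Xt$ of the slabs.
\end{enumerate}
\end{definition}

We record some consequences of Section \ref{sec_flips}.

The space $\ft_{\mathcal I}^\perp$ consists of the vectors of the paths in $\bar\Gamma$ which vanish on the zones. In particular, $\ft_1$ and $\ft_2$ are contained in $\ft_{12}$. Modulo $\ft_{\mathcal I}^\perp$, the boundary monomials rationally span its symplectic orthogonal.

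The inner edge equations are triangular with unit diagonal, and they determine the shapes of a slab successively from $\Xb$. So $g^{-1}(\e(\fs_{\mathcal I}))$ is an open subset of the space of all $\Xb$ and all zone shapes. Inside it, $Y_{\mathcal I}$ is the locus where each $\Xb$ is trivial on the radical of $\Gamma$. Both are smooth and irreducible. Each slab carries a framed representation of $\pi_1\Sigma$, which is determined by either $\Xb$ or $\Xt$.

On an edge vector, $\nu+Q$ counts modulo $2$ the pairs of adjacent edges of a tetrahedron which are both equal to the given edge. Each pair lies in one face, and faces are glued in pairs, so this number is even. We may therefore choose $\epsilon\in\fs_{\mathcal I}$.

\begin{theorem}\label{thm_fam}
Each $\ft_{\mathcal I}$ is a family, and $e_0$ is a section of the associated bundle $\E$.
\end{theorem}

\subsection{Regularity at the taut point}

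\begin{lemma}\label{lem_taut}
No polar hyperplane of $\Psi$ contains a line $\xi=xw$ with $w\in\Lambda^*$. None contains a point $(x,0)$ with $x>0$.
\end{lemma}

\begin{proof}
The point $\xi=0$ corresponds to the angles $(\pi(1+x),0,0)$. Write \eqref{tet} as $\psi=(e^{-\sbb_j}-e^{-\sbb_j}e^{-\sa_j})\psi$. Each of the two terms increases one of the two zero angles by $2\pi x$. Iterate this $l$ times in every tetrahedron. Then $\Psi(x,\xi+xw)$ becomes a finite sum of translates of $\Psi$ with entire coefficients. In each term, the two small angles of a tetrahedron are $2\pi x(i,l-i)+O(x)$, for some $0\le i\le l$. Let $\mathsf c_j\in\{\sa_j',\sbb_j\}$ be the corner carrying the smaller one.

We may change the angles by $\omega(\lambda,\cdot)$, for $\lambda\in\Lambda_\R$, without changing $\xi$. We claim that some $\lambda$ increases all the $\mathsf c_j$. If not, Gordan's alternative gives a nonzero vector $\sum t_j\mathsf c_j$ in $\Lambda_\R$ with all $t_j\ge0$. It is the vector of a closed path with $k_i=\max(0,-\langle e_i,u_i\rangle)$. This is the rule by which shear coordinates of measured laminations change under flips. We would get a nonzero compactly supported measured lamination fixed by $\varphi^m$, which is impossible.

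Add a large fixed multiple of $x\lambda$ to each term, and then take $l$ large. For small $x$, every term now lies in the tube. This proves the first statement.

Consider now a polar hyperplane through a point $(x_1,0)$. By the first statement, it has $\beta\neq0$. Since $\xi=0$ lies in the closure of the tube, the hyperplane enters the tube for $x$ on one side of $x_1$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm_fam}}
We omit the index $\mathcal I$. The statement about $e_0$ follows from Lemmas \ref{lem_taut} and \ref{lem_bundle}.

\emph{Step 1: factorization on $\fs$.} Let $x>0$ be rational and let $\xi\in\fs$ be generic. By Lemma \ref{lem_taut}, $\Psi$ is holomorphic at $(x,\xi)$ and at its translates in $\fs$. It satisfies \eqref{skein} on $\fs$ for generic $x$, and hence for our $x$. Its central translates therefore satisfy the following classical equations on the boundary monomials (we use \eqref{sym} if $x$ is not even):
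\begin{itemize}
\item the relations $z''_j=1-1/z_j$ in the zones;
\item the values of the remaining edge and peripheral monomials, as prescribed by $\xi$;
\item for each slab, the equality of the functions $\operatorname{tr}(\alpha^2)$ and of the peripheral eigenvalues at $\Xb$ and $\Xt$.
\end{itemize}
Let $\mathcal Z$ be the set of solutions. The peripheral eigenvalues are generic, so the representations are irreducible and $\Xb$ determines $\Xt$ up to finitely many choices. The $\Xb$ for which some flip degenerates form a proper subvariety. By counting dimensions, they do not occur over a generic $\xi$. So $\mathcal Z$ is a finite set, and each of its points has all flips nondegenerate.

Approach $\xi$ along a generic line in $\Lambda^*_\C$. Some branches converge in $Y$. Let $\Psi'$ be the limit of the sum of the terms $\Psi_z$ over the other branches. The boundary monomials of such a branch cannot converge to a point of $\mathcal Z$, because all its shapes would then converge, flip by flip. Choose a Laurent polynomial $f$ in the boundary monomials whose limits along these branches avoid $f(\mathcal Z)$.

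The polynomial $\prod(t-f(z))$ over these branches, suitably rescaled, has a nonzero limit $R(t)$. Then $R(f)$ annihilates $\Psi'$ and has no zero on $\mathcal Z$. The equations of $\mathcal Z$ also annihilate $\Psi'$. By the Nullstellensatz, $\Psi'=0$.

\emph{Step 2: passage to $\ft$.} Consider an arc over $\e(\fs)$ whose image tends to a generic point of $\e(\ft)$. By \eqref{tame}, its valuation vector lies in $\ft^\perp$. So all its boundary monomials have finite nonzero limits.

The limits of $\Xb$ and $\Xt$ define the same framed representation. Otherwise the conjugating elements would diverge. The first representation would fix a point $\zeta$, the second a point $\zeta'$, and each puncture would have flag $\zeta$ in the first or flag $\zeta'$ in the second. The two triangulations have triangles with the same triples of punctures, and the three flags of a triangle are distinct. This is a contradiction.

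So the limit of $\Xb$ determines that of $\Xt$. Counting dimensions again shows that the arc converges in $Y$. The limit is a generic point of $Y_{\mathcal I}$, and $g$ is \'etale there by Lemma \ref{lem_geo}. We choose $\mathcal U$ so that all branches over $\e(\fs)$ are regular near $\mathcal U$. The formula of Step 1 then extends holomorphically to the good points, for fixed $x$.

For joint holomorphy in $(x,\xi)$, suppose that a polar hyperplane of the restriction to $\fs$ passes through a good point. By Lemma \ref{lem_poles}, its image in $\e(\fs)$ depends only on $(a,c)$ modulo a fixed integer. So it passes through good points for a dense set of $x$. For all but a discrete set of these it is a pole of $\Psi(x,\cdot)$, which is a contradiction. This proves condition (1) of Definition \ref{def_fam}.

\emph{Step 3: independence.} The zone shapes and $\xi$ determine $z$. So the functions $B_z$ on $\ft_\Z$ have distinct central multipliers, and it suffices to show that each is nonzero. This means that $\psi_z$ has a nonzero projection to the appropriate eigenspace of $\Lambda\cap\ft^\perp$. By \eqref{sym} we may take $x$ even. For each slab, \eqref{path} shows that $\op$ factors through this projection, and $\op(\psi_z)$ is invertible. \qed

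\section{Limit points of large volume}\label{sec_rig}

\subsection{Almost rigidity}
Let $V_1=\Vol(M_\varphi)$. A framed representation is a representation $\rho$ of $\pi_1\Sigma$ with an equivariant map $f$ from the set of cusps of the universal cover to $\mathbb P^1$. Let $\D_l(f)$ be the sum of $D$ over the tetrahedra of $l$ consecutive periods.

\begin{proposition}\label{prop_rig}
For any sequence $(\rho_l,f_l)$ we have $\limsup|\D_l(f_l)|/l\le V_1$. If $\D_l(f_l)/l\to-V_1$, then for a proportion of the periods tending to $1$, the character of $\rho_l$ in that period is arbitrarily close to the one given by $z_*$.
\end{proposition}

\begin{proof}
Conjugating if necessary, we treat the sign for which the limiting character is the hyperbolic one. Let $t\in\pi_1M_\varphi$ be the stable letter. Along a subsequence, the cocycles $\frac1l\sum_{j<l}D\circ f_l\circ t^j$ converge pointwise to a $\pi_1M_\varphi$-invariant cocycle $\mathbf c$ on the cusps. It is bounded by the volume $v_3$ of the regular ideal tetrahedron. Its value on the fundamental class is $\bar D=\lim\D_l(f_l)/l$.

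Let $\pi$ be an equivariant Borel map from $\mathbb H^3$ to the cusps, which sends small horoballs to their centers. For every geodesic simplex $\Delta$, the transfer formula \cite{BBI} gives
$$\int_{\pi_1M_\varphi\backslash\operatorname{Isom}\mathbb H^3}\operatorname{sign}(h)\,\mathbf c(\pi(h\Delta))\,dh=\frac{\bar D}{V_1}\operatorname{vol}(\Delta),$$
where $dh$ is the invariant probability measure. This is an identity of cochains, because every triangle is fixed by a reflection. Letting $\Delta$ tend to a regular ideal simplex gives $|\bar D|\le V_1$.

Suppose that $\bar D=V_1$. Choose $j$ and an orientation-preserving $h$ at random. The formula shows that, for a fixed nearly regular $\Delta$, the simplex $f_lt^j\pi(h\Delta)$ is nearly regular with high probability.

Let $p_R(\zeta)$ be the point at distance $R$ from a base point in the direction $\zeta$. Let $H_j(h)$ be the M\"obius map which sends $h\zeta$ to $f_lt^j\pi(hp_R(\zeta))$ for $\zeta=0,1,\infty$. Let $l\to\infty$ and then $R\to\infty$. We claim that, for every $\zeta$, the image of this point under $(H_j(h)h)^{-1}$ tends to $\zeta$ in probability.

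For a vertex $\zeta$ of the regular ideal tessellation, this follows by reflecting finitely many times. These vertices are dense in the sphere. The general case follows by using one more simplex, which is arbitrarily close to regular. The same argument applies to any family of points converging to $\zeta$. Hence $H_j(h)^{-1}H_j(hh')\to1$ in probability, for each fixed $h'$ and for $h$ in a compact set.

By Fubini's theorem, for most $j$ the map $H_j$ is nearly constant on most of any given compact set. For $\gamma\in\pi_1\Sigma$ we have
$$\rho_l(t^j\gamma t^{-j})\,H_j(h)=H_j(\gamma h)\,\gamma .$$
Applying this to a finite set of generators proves the second statement.
\end{proof}

\begin{lemma}\label{lem_cont}
The sum of $D$ over a block of periods is a continuous function of the framed representation, wherever the first and last layers are nondegenerate.
\end{lemma}

\begin{proof}
Subdivide barycentrically all the cells which are not in these two layers. Send the new vertices equivariantly to generic points of $\mathbb P^1$. By the cocycle identity the sum does not change, and all the simplices are now nondegenerate.
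\end{proof}

\subsection{Classes of limit points}
Write $\ft=\ft_{12}$. Let $\widehat Y$ be the normalization of $\e(\ft)$ in the function field of $Y_{12}$. Its points over $1$ are called \textbf{limit points}. We identify a neighborhood of $1$ in $\e(\ft)$ with a neighborhood of $0$ in $\ft$.

\begin{lemma}\label{lem_lim}
The function $\D$ has a limit $\D(y)$ at each limit point $y$. So does the sum of $D$ between two layers whose shear coordinates are units at $y$.
\end{lemma}

\begin{proof}
Up to a constant factor and torsion, a flip changes the class $\sum\langle e,f\rangle X_e\wedge X_f$ by $z_j\wedge z_j''$ \cite{FG}. So the sum of the $z_j\wedge z_j''$ over the tetrahedra considered equals the boundary terms of the two layers, if any, plus terms of the form $u\wedge g^w$.

Choose a resolution on which all shapes are maps to $\mathbb P^1$ and the fiber over $y$ is a divisor. The sum of $D$ is continuous on it. Specialize the identity to a component of the fiber. The functions $g^w$ become $1$, and the boundary terms become constant. So the differential of the sum of $D$ vanishes on that component. The fiber is connected because $\widehat Y$ is normal.
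\end{proof}

Call $y$ \textbf{large} if $\D(y)\le-V$. The zones have bounded size. So, for $m$ large enough, Proposition \ref{prop_rig} has the following consequence. Whenever $\D(z)\le-V+1$, each of the two slabs contains a layer, far from its ends, where the character is very close to that of $z_*$. We fix such an $m$.

The characters $\rho_1,\rho_2$ of the two slabs are then bounded near a large point $y$, hence holomorphic there. For each value of $(\rho_1,\rho_2)(y)$, we choose one such \textbf{middle layer} in each slab. Flags are fixed points of nontrivial parabolics. So the shapes are units at $y$ in as many periods around the middle layers as we wish. The two middle layers cut $M$ into two parts, one containing each zone. Accordingly $\D=\D_1+\D_2$, where $\D_i$ includes $F_i$.

\begin{definition}[Classes]
\begin{enumerate}
\item A \textbf{class} is the set of all large points with a given value of $(\rho_1,\rho_2,\D_1,\D_2)$.
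\item An irreducible germ $H\subset\ft$ at $0$ is \textbf{$i$-regular} if no $S\in\Lambda$ which vanishes on $H$ has a component in the tetrahedra of $F_i$.
\end{enumerate}
\end{definition}

For instance, $\ft_i$ is $i$-regular. By \eqref{tame}, the shapes of $F_i$ are units on $\widehat Y$ over a generic point of an $i$-regular germ.

\begin{lemma}\label{lem_class}
\begin{enumerate}
\item A class which meets the closures of both $Y_1$ and $Y_2$ is equal to $\{z_*\}$.
\item Let $H$ be a prime divisor germ. If a branch near a large point leaves $Y$ over the generic point of $H$, then $H$ is $i$-regular for some $i$.
\item Let $H$ be $i$-regular. Consider two points of $\widehat Y$ over a generic point of $H$, which lie near large points $y,y'$ with $\D(y)=\D(y')$. If they have the same shapes in $F_i$, then $y$ and $y'$ are in the same class.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On $Y_2$, the two slabs and $F_1$ carry a single framed representation. So the limiting characters agree across $F_1$. By Lemma \ref{lem_cont}, $\D_1$ is the volume of the limiting representation on the corresponding part of $M$. The same holds across $F_2$, using $Y_1$. We obtain a representation of $\pi_1M$ whose volume is at most $-V$. By volume rigidity \cite{Fr}, it is the one given by $z_*$. Starting from a middle layer, all shapes then converge to those of $z_*$, flip by flip.

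(2) Let $S\neq0$ be the valuation vector of the branch. It vanishes around the middle layers, so $S=S_1+S_2$, with $S_i$ supported in the part containing $F_i$. No edge meets both supports, and the peripheral vectors can be taken in a middle layer. Hence $S_1$ and $S_2$ lie in $\Lambda$. As in \eqref{tame}, both vanish on $H$.

Modulo $\ft^\perp$, which has no component in the zones, the vectors vanishing on $H$ span at most a line. So $H$ is $2$-regular if $S_1\notin\ft^\perp$, and $1$-regular if $S_2\notin\ft^\perp$.

In the remaining case all boundary monomials are units along the divisor. Its image in the torus of boundary monomials has codimension one in the closure of $Y_{12}$. This image lies in the locus where a flip of one slab degenerates. So it is a product, with the whole space of zone shapes as one factor. A monomial which is constant on it has no component in the zones.

(3) The shapes of $F_i$, together with $\xi$, give the shear coordinates at one end of each slab. So the two points have the same framed representations on both slabs. Letting them tend to $y$ and $y'$ over $H$, we see that the characters agree, and so do the middle layers. By Lemma \ref{lem_cont}, the two points have the same $\D_i$. Hence $\D_i(y)=\D_i(y')$, and the other summand agrees as well.
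\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

\subsection{The recursion}
We use the family $\ft=\ft_{12}$. We include generators of the lattices of $\ft_1$ and $\ft_2$ among the chosen shifts. For an interval $I$, we define two kinds of spaces of sections of $\E$.
\begin{itemize}
\item The space $\mathcal H$ is spanned by the restrictions to $\xi=0$ of the $W_\gamma e_0$, for all words $\gamma$ defined on $I$.
\item For $i=1,2$, the space $\K_i$ consists of the meromorphic sections over $\xi\in\ft_i$ near $0$ which are annihilated by $B_z(x,\xi)$, for generic $z\in Y_i$ and all but finitely many even $x\in I$.
\end{itemize}
We choose a compact $I$ for which these three spaces have maximal rank among all subintervals, and to which Proposition \ref{prop_cusp} applies.

Restrict $\K_i$ to a generic line of $\ft_i$, and let $\K_i^0$ be its limit at $\xi=0$ in the Grassmannian. Put
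$$\K=\K_1^0+\K^0_2,\qquad\mathcal Q=(\mathcal H+\K)/\K .$$
We choose $x_0=\delta(0)\in I$ outside a finite set. Then all these spaces are subbundles near $x_0$, and the finitely many maps $W_\gamma$ and sections used to generate them are regular there.

By maximality, they are all stable under $A$. For the same reason, $\K_i$ is stable under $\mathsf s_u$ for integral $u\in\ft_i$. Since $z_0\in Y_i$, the covector $B_{z_0}(x,0)$ descends to $\mathcal Q$ for even $x$ near $x_0$.

By \eqref{eigen}, the eigenvalues of $A(x_0,0)$ on $\E$ have moduli $e^{-\D(y)/\pi}$, where $y$ runs over the limit points. The quotient $\mathcal Q$ discards the unwanted ones.

\begin{theorem}\label{thm_gap}
On the fiber $\mathcal Q(x_0)$, the map $A$ has at most one eigenvalue of modulus at least $e^{V/\pi}$, counted with multiplicity. If there is one, its modulus is $e^{V/\pi}$.
\end{theorem}

We work on the slice $x=x_0$. Let $f=W_\gamma e_0$ be one of the generators of $\mathcal H$. For a class $C$, define a meromorphic section $f_C$ by requiring $B_z(f_C)=B_z(f)$ for the branches near $C$, and $B_z(f_C)=0$ for the others.

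\begin{lemma}\label{lem_hartogs}
The section $f_C$ of $\E$ is holomorphic at $\xi=0$.
\end{lemma}

\begin{proof}
By Hartogs' theorem, it suffices to check this at a generic point of each prime divisor germ $H$.

Suppose first that all branches near $C$ stay in $Y$ there. The pairings of $f_C$ with $\E^+$ are sums of terms $O(1/|\Jac|)$, by \eqref{kappa}. On $Y_{12}$, the function $\Jac$ is a unit times the Jacobian of the map to $\e(\ft)$. So the pairings are locally square integrable, hence holomorphic.

Otherwise $H$ is $i$-regular for some $i$, by Lemma \ref{lem_class}(2). Multiplying $e_0$ by a monomial in the shapes of $F_i$ replaces its pairings by central translates of $\Psi$. If a polar hyperplane contained such a translate of $H$, it would be invariant under that translation, because $H$ is $i$-regular. It would then already be polar for the pairings of $e_0$, contrary to Lemma \ref{lem_taut} and the choice of $x_0$. So the product of $f$ with any polynomial in these shapes is holomorphic along $H$.

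Let $\Pr$ be the spectral projector of $A(x_0,\xi)$ for the eigenvalues whose modulus at $\xi=0$ is $e^{-\D(C)/\pi}$. It is holomorphic. By Lemma \ref{lem_class}(3),
\begin{equation}\label{proj}
f_C=\Pr(R\cdot f),
\end{equation}
where $R$ is a polynomial in the shapes of $F_i$ with coefficients holomorphic near the chosen point of $H$.
\end{proof}

\begin{lemma}\label{lem_null}
If $C$ does not meet the closure of $Y_i$, then $f_C(0)\in\K_i^0(x_0)$.
\end{lemma}

\begin{proof}
Let $\xi\in\ft_i$ be generic and small. The shapes of $F_i$ act on the fiber of $\E$ at $(x_0,\xi)$ through the $\mathsf s_u$, $u\in\ft_i$. A point of $\widehat Y$ over $\xi$ which has the same shapes in $F_i$ as a point of $Y_i$ is equal to that point, by continuity along the flips. So there is a polynomial $R'$ in these shapes which vanishes at the points of $Y_i$ and acts as the identity on the other generalized eigenspaces.

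At $\gamma(x_0,\xi)$ we have $R'e_0=\sum r_ue_u$, with all $u\in\ft_i$. This element is annihilated by $B_z$ for every $z\in Y_i$, so it vanishes in the fiber of the family $\ft_i$. The point is good for that family. So the element is a combination of the values of relations $e_u-\sum_jh_{uj}e_{u_j}$ of that family, where the $e_{u_j}$ form a local basis and the $h_{uj}$ are holomorphic.

Regard these relations as sections of $\E$ over $\ft_i$. They are annihilated by the $B_z$, $z\in Y_i$, so $W_\gamma$ sends them into $\K_i$. Hence $R'f\in\K_i(x_0,\xi)$.

By hypothesis $f_C=(R'f)_C$. Formula \eqref{proj} also holds along $\ft_i$, and its operators preserve $\K_i$. So $f_C(\xi)\in\K_i(x_0,\xi)$. We let $\xi$ tend to $0$ along the chosen line and use Lemma \ref{lem_hartogs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gap}]
The projection of $f(x_0,0)$ to the eigenvalues of modulus at least $e^{V/\pi}$ is $\sum_Cf_C(0)$. By Lemmas \ref{lem_class}(1) and \ref{lem_null}, it is congruent to $f_{\{z_*\}}(0)$ modulo $\K(x_0)$. There is only one branch at $z_*$. So all these vectors lie on one line, independent of $f$, on which $A$ acts by a scalar of modulus $e^{V/\pi}$.
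\end{proof}

\subsection{The dominant solution}
We must check that the dominant solution of the recursion does not vanish on the section $W_{\delta^{-1}}e_0$, which computes the state sums near $x=0$.

\begin{proposition}\label{prop_formal}
There is a covector $\beta$ on $\mathcal Q$, with coefficients in $\C((x-x_0))$, such that:
\begin{enumerate}
\item its line is invariant under $A$, with leading eigenvalue of modulus $e^{V/\pi}$;
\item $\beta(W_{\delta^{-1}}e_0)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct $\beta$ at $x=0$, and then transport it by $\delta$.

At $x=0$ and generic $\xi$, the shifts commute and have simple joint spectrum. Let $z(\xi)$ be the branch through $z_*$. Its eigencovector lifts uniquely to a formal power series $\beta$ in $x$, whose line is invariant under the shifts and which satisfies $\beta(e_0)=1$. The series $\beta_u=\beta(e_u)$ have meromorphic coefficients, and
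$$\beta_u\equiv z(\xi)^u\pmod x,\qquad\beta_{u+u'}(\xi)=\beta_u(\xi)\,\beta_{u'}(\xi+xu).$$

The coefficients are in fact holomorphic at $\xi=0$. Indeed, $\beta$ satisfies the relations \eqref{tet} in the zones and \eqref{skein} in the slabs. At $x=0$, these cut out the image of $Y_{12}$ near $z_*$ as a reduced subscheme. This is because traces give an immersion of the boundary-parabolic framed representations there. Since $g$ is \'etale at $z_*$, the derivative of the relations with respect to the $\beta_u$, for $u$ in a basis, is injective. At order $x^l$, the relations express this derivative, applied to the $l$-th coefficients, in terms of lower coefficients and their derivatives. The claim follows by induction on $l$.

The map $W_{\mathsf p}$ commutes with the shifts. By uniqueness it preserves the line of $\beta$, with a formal multiplier $\lambda(x,\xi)$. Commutation shows that $\lambda(x,\xi+xu)/\lambda(x,\xi)$ is a ratio of two values of $\beta_u$. By induction, each coefficient of $\log\lambda$ has a holomorphic differential, so it is holomorphic. We may therefore restrict $\beta$ and $\lambda$ to $\ft_i$ and to $\xi=0$. By \eqref{lambda}, $|\lambda(0,0)|=e^{V/\pi}$.

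It remains to show that the transported covector annihilates $\K_i$. If it did not, then for generic $\xi\in\ft_i$ the leading coefficient of its restriction would be a joint eigencovector of the $\mathsf s_u$ on $\K_i(x_0,\xi)$, with eigenvalues $z(\xi)^u$. On $\E$, this joint eigenvalue is simple, as we saw in the proof of Lemma \ref{lem_null}. Its eigencovector $B_{z(\xi)}$ annihilates $\K_i$, so the eigenvalue does not occur on $\K_i$. Hence $\beta$ annihilates $\K_i$, and by holomorphy at $\xi=0$ it annihilates $\K_i^0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $m_0$ be a multiple of the integer $m_1$ of Proposition \ref{prop_trace}, large enough for Sections \ref{sec_lay} and \ref{sec_rig}. Let $m$ be a multiple of $m_0$.

The word $\mathsf p$ sends $2k/N$ to $2k/(N+4k)$. So it suffices to treat one orbit $x_j=2k/(N+4kj)$ at a time. Let $u_j$ be the covector $B_{z_0}(\delta x_j,0)$ on $\mathcal Q$. By \eqref{lambda}, we can rescale the $u_j$ by factors bounded above and below so that
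$$u_{j+1}=u_j\,A(\delta x_j,0)\qquad\text{for large }j.$$
The matrices are analytic in $1/j$. By Theorem \ref{thm_gap} and Proposition \ref{prop_formal}, their limit has a simple eigenvalue of modulus $e^{V/\pi}$, and all its other eigenvalues are strictly smaller in modulus.

The Poincar\'e--Perron theorem \cite{El} gives the following alternative:
\begin{enumerate}
\item[(a)] $\limsup\|u_j\|^{1/j}<e^{V/\pi}$; or
\item[(b)] $\|u_j\|^{1/j}\to e^{V/\pi}$, and the line of $u_j$ tends to the dominant eigenline.
\end{enumerate}
In case (b), the line of $u_j$ is asymptotic to all orders to the line of $\beta$, because the recursion contracts projective space near the dominant eigenline.

Let $\gamma$ be a word defined at $0$. Then $W_{\gamma\delta^{-1}}e_0$ is a section of $\mathcal H$ which is meromorphic at $x_0$. Up to bounded factors, the modulus of its value under $u_j$ is $J_{\gamma x_j}(\Tl)$.

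Suppose that (a) holds. Since $1/x_j=2j+O(1)$, Theorem \ref{thm_low} gives $J_{-1/x_j}(\Tl)\to0$. But this number does not depend on $j$, by \eqref{sym}, and it is nonzero by Proposition \ref{prop_trace}(2). So (b) holds.

Take for $\gamma$ the empty word. By Proposition \ref{prop_formal}(2), $J_{x_j}(\Tl)$ and $\|u_j\|$ agree up to a power of $j$. Therefore
$$\log J_{x_j}(\Tl)=\frac{V}{\pi}\,j+o(j)=\frac{V}{4k\pi}(N+4kj)+o(j).$$
Proposition \ref{prop_trace}(1) completes the proof. \qed

\appendix
\section{Glossary}\label{app}

\begin{itemize}
\item \textbf{Gluing data} (Section \ref{sec_sums}). $P$ is the symplectic lattice of corners, and $\Lambda$ is the Lagrangian of edges and fiber slopes. $Y$ is the space of shapes, $g$ is the gluing map and $\D$ is the volume. The hyperbolic solution is $z_0$, and $z_*\in\{z_0,\bar z_0\}$ has volume $-V$.
\item \textbf{Quantum objects} (Sections \ref{sec_sums} and \ref{sec_int}). $q=e^{i\pi x}$, and $\xi$ is the error in the gluing equations. $B_z$ is the state sum with a monomial inserted, and $J_x$ is the modulus of the state sum at $z_0$. $\Psi$ is the state integral.
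\item \textbf{The cocycle} (Section \ref{sec_coc}). $W_\gamma$ acts on the bundle $\E$. The word $\mathsf p$ sends $x$ to $x/(1+2x)$, and $\mathsf r$ sends $x$ to $-1/x$. $A$ is the cocycle of $\delta\mathsf p\delta^{-1}$.
\item \textbf{The layered triangulation} (Sections \ref{sec_lay} to \ref{sec_proof}). $\ft_{\mathcal I}$ allows errors only in the zones $F_i$, $i\in\mathcal I$, and $Y_{\mathcal I}$ is the corresponding variety of solutions. $\mathcal Q$ is the bundle which carries the recursion.
\end{itemize}

\end{document}
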